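\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand\introsubsec[1]{\smallskip\noindent\textbullet~\textbf{#1.}~}
\newcommand\subsubsec[1]{\smallskip\noindent\textbullet~\emph{#1.}~}
\def\pa{\partial}\def\bp{\bar\partial}\def\ve{\varepsilon}
\def\ee{\mathrm{e}}\def\dd{\mathrm{d}}\def\tO{\widetilde O}
\def\E{\mathbf{E}}\def\P{\mathbf{P}}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cS{\mathcal{S}}\def\cQ{\mathcal{Q}}\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Det}{Det}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}\renewcommand\themain{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}\newtheorem*{eg*}{Example}
\theoremstyle{remark}\newtheorem*{rmk*}{Remark}

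\begin{document}
\title[Coulomb gas on a compact Riemann surface]{Debye screening and the conformal anomaly of the Coulomb gas on a compact Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-component Coulomb gas on a compact Riemann surface at inverse temperature $0<\beta\le2$.
We prove that its correlations decay at the Debye rate.
Combining this with Ward's equations, we establish, in every genus and for every smooth metric, the expansion of the free energy predicted by Jancovici, Manificat and Pisani and by Zabrodin and Wiegmann.
The logarithmic term is $-\frac{\chi}{12}\log N$, and the constant term is given by the inverse partition function of the Gaussian free field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Jancovici, Manificat and Pisani \cite{JMP} proposed that a two-dimensional Coulomb fluid is governed by conformal field theory, even though its particle correlations should have short range. They predicted that the finite-size correction to its free energy is that of the Gaussian free field with the opposite sign. Zabrodin and Wiegmann \cite{ZW} derived the constant term of the free energy from a formal iteration of Ward's equations. On curved surfaces this term is known as the gravitational anomaly, see \cite{CLW,FK}.

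These predictions have been confirmed in the determinantal case $\beta=2$; see \cite{Fo,KMMW,SY,Bo} for compact surfaces and \cite{BKS} for radial potentials in the plane. For other values of $\beta$, the expansions known to us \cite{LS,BBNY,AS} identify the term of order $N$ and leave an error at least as large as a positive power of $N$. The screening property behind the predictions has been proved for certain very weakly coupled systems by cluster expansions, see \cite{BF,Im,Ya}.

The goal of this paper is to prove both screening and the expansion of the free energy in the whole range $0<\beta\le 2$, on every compact Riemann surface.

\introsubsec{Coulomb gas and screening charges}
Let $M$ be a closed connected oriented surface of genus $g$, and let $\chi=2-2g$. Let $\rho$ be a smooth Riemannian metric of area one, with area element $\dd x$, distance $d$, curvature $K$, and Laplacian $\Delta\le0$. The metric makes $M$ a Riemann surface. Green's function $G$ and its finite part $m$ are defined by
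$$-\Delta_xG(x,y)=2\pi(\delta_y-1),\quad \int G(x,y)\,\dd x=0,\quad m(x)=\lim_{y\to x}\big(G(x,y)+\log d(x,y)\big).$$
The \emph{Coulomb gas} is the probability measure $\P$ on $M^N$ with density proportional to $\ee^{-\beta H}$, where
$$H=\sum_{i<j}G(x_i,x_j)+\frac12\sum_i m(x_i).$$
Its partition function is
$$Z_N(\rho)=\frac{N^{\beta_*N}}{N!}\int_{M^N}\ee^{-\beta H}\,\dd x_1\cdots\dd x_N,\qquad \beta_*:=1-\frac\beta4 .$$
The power of $N$ amounts to measuring lengths in the metric $N\rho$, in which the gas has density one.

In the calculus of Kang and Makarov \cite{KM}, $\ee^{-\beta H}$ is the correlation of $N$ exponentials of the free field, each of charge $\sqrt{\beta/2}$. These are the screening charges, i.e.\ the fields of conformal dimension one, of the theory with
$$b=\sqrt{\beta/8}-\sqrt{2/\beta},\qquad c=1-12b^2 .$$

\introsubsec{Partition function}
Let $\Det(\rho)$ be the $\zeta$-regularized product of the non-zero eigenvalues of $-\Delta$. The partition function of the Gaussian free field is a multiple of $\Det(\rho)^{-1/2}$.

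\begin{main}\label{A}
Let $0<\beta\le2$. There are constants $\mathfrak f(\beta)$, $\mathfrak c(\beta,g)$ and $\delta>0$ such that for every $(M,\rho)$,
$$\log Z_N(\rho)=\mathfrak f(\beta)N-\frac{\chi}{12}\log N+\frac12\log\Det(\rho)+\mathfrak c(\beta,g)+O(N^{-\delta}).$$
The error is uniform on $C^\infty$-compact sets of metrics.
\end{main}

\begin{eg*}
On the flat torus with modular parameter $\tau$,
$$Z_N\sim \mathrm{const}\cdot\ee^{\mathfrak f(\beta)N}\sqrt{\mathrm{Im}\,\tau}\,|\eta(\tau)|^2,$$
where $\eta$ is the Dedekind function. For $\beta=2$, see \cite{Fo}.
\end{eg*}

\introsubsec{External potentials and the central charge}
The next theorem is the formula of Zabrodin and Wiegmann for a droplet that covers the surface.

\begin{main}\label{B}
Let $0<\beta\le2$, and let $Q$ be a smooth real function with $\int Q=0$ and $\sigma:=1+\Delta Q/(2\pi\beta)>0$. Then
\begin{align*}
\log\E\,\ee^{-N\sum_iQ(x_i)}={}&\frac{N^2}{4\pi\beta}\int|\nabla Q|^2-\beta_*N\int\sigma\log\sigma\\
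&-\frac{c}{96\pi}\int|\nabla\log\sigma|^2-\frac1{24\pi}\int K\log\sigma+O(N^{-\delta}).
\end{align*}
\end{main}

\introsubsec{Debye screening}
Both theorems rest on the following estimate. The norms are those of $L^2(\P)$, and $\nabla$ is the gradient on $M^N$.

\begin{main}\label{C}
Let $0<\beta\le2$ and suppose that $\lambda:=2\pi\beta N+2\beta_*\min K>0$. Let $F,F'$ be real symmetric Lipschitz functions which depend only on the particles in closed sets $S,S'$, respectively. Then for $0\le a<1$,
$$|\Cov(F,F')|\le\frac{\ee^{-a\sqrt\lambda\,d(S,S')}}{(1-a^2)\lambda}\,\|\nabla F\|\,\|\nabla F'\|+\epsilon_N\sup|F|\,\|F'\| .$$
In genus zero, $\epsilon_N=0$. In positive genus we assume that $S$ lies in a fixed closed disc, and then $\epsilon_N=O(N^{-A})$ for every $A$.
\end{main}

Note that $\sqrt{2\pi\beta N}$ is the inverse screening length of the Debye--H\"uckel theory.

The proof uses the fact that $\log|z-w|$ is pluriharmonic off the diagonal. As a result, the $\bp$-Laplacian of the Gibbs measure acts on $(0,1)$-forms one particle at a time, with a mass term. The condition $\beta\le2$ is used exactly once: it ensures that a symmetric square integrable holomorphic function has no poles on the diagonals.

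For $a=0$ the argument is H\"ormander's inequality \cite{Ho}, with the complete metrics of \cite{De}. The representation of covariances by a Laplacian on forms is due to Helffer and Sj\"ostrand \cite{HS}, and the exponential weights to Agmon \cite{Ag}. The complex geometry of such Gibbs measures is also central in the work of Berman \cite{Be}.

\introsubsec{Eguchi--Ooguri equation}
On a torus, the derivative $2\pi i\,\pa_\tau\log Z$ of the free field partition function equals the one-point function $\E\,T$ of the Virasoro field, see \cite{KM}. The following theorem shows that $2\pi i\,\pa_\tau\log Z_N\to-\E\,T$, and gives the corresponding statement for all deformations in every genus.

\begin{main}\label{D}
Let $0<\beta\le2$. For a smooth family $\rho_t$ of metrics of area one,
$$\frac{\dd}{\dd t}\log Z_N(\rho_t)=\frac12\frac{\dd}{\dd t}\log\Det(\rho_t)+O(N^{-\delta}),$$
uniformly when $(\rho_t,\dot\rho_t)$ ranges over a $C^\infty$-compact set.
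\end{main}

We do not treat $\beta>2$ or droplets with a boundary, and we do not compute $\mathfrak f$ or $\mathfrak c$.

\section{Coulomb gas on a compact Riemann surface}\label{s:gas}

In this section we collect rough estimates, valid for all $\beta>0$. We use them to show that the image of the gas in the Jacobi variety is almost independent of the particles in a disc.

\subsection{Conventions}
Constants may depend on $\beta$ and are uniform on $C^\infty$-compact sets of metrics. The exponent $\delta>0$ may decrease from line to line. We put
$$h=N^{-1/2},\qquad \ell=h\log^2N,\qquad \cS[f]=\sum_if(x_i).$$
The symbol $\tO$ means $O$ up to a power of $\log N$. We write $X\approx Y$ if $X-Y=O(N^{-A})$ for all $A$. An event holds \emph{with high probability} if its probability is $\approx1$.

We fix finitely many smooth closed discs whose interiors cover $M$, and let $U$ be one of them. A smooth function $V$ is \emph{admissible} if it is supported in $U$, $|V|\le C\log N$, and $|\Delta V|\le\pi\beta N$. Then $|\nabla V|\le CN$. Let $\P^V$ be the probability measure proportional to $\ee^{-\cS[V]}\P$. In Sections \ref{s:gas} and \ref{s:debye} we work with $\P^V$ for an admissible $V$ and omit the superscript.

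Let $n_1$ be the density of $x_1$, and let $n_2$ be $(N-1)/N$ times the density of $(x_1,x_2)$. These are the correlation functions relative to the area of $N\rho$. The truncated function $n_2^T=n_2-n_1\otimes n_1$ satisfies
\begin{equation}\label{neutral}
N\int n_2^T(x,y)\,\dd y=-n_1(x).
\end{equation}

\subsection{Green's function and kernels}
In a holomorphic chart the metric is $\rho(z)|\dd z|^2$, and $G+\log|z-w|$ is smooth. Let $\vartheta=(\vartheta_1,\dots,\vartheta_g)$ be a basis of holomorphic $1$-differentials with $\int\vartheta_j\bar\vartheta_k\,\dd^2z=\delta_{jk}$. Off the diagonal,
\begin{equation}\label{ddG}
\pa_z\bp_zG=\frac\pi2\rho(z),\qquad \pa_z\bp_wG=-\frac\pi2\,\vartheta(z)\cdot\overline{\vartheta(w)}.
\end{equation}
The second identity is the formula for $\E\,J\bar J$ in \cite[\S4.1]{KM}.

A \emph{normal coordinate} at $p$ is a holomorphic coordinate with $z(p)=0$ and $\rho(z)=1+a_p|z|^2+O(|z|^3)$. We obtain one from a fixed chart by a cubic polynomial which depends smoothly on $p$.

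By a \emph{kernel} we mean a real symmetric function $k$ on $M\times M$ which is smooth off the diagonal and, near the diagonal, is the sum of a smooth function and
$$\mathrm{Re}\,\frac{u(x)-u(y)}{z(x)-z(y)},\qquad u\text{ smooth}.$$
In a normal coordinate at $x$, the mean of $k(x,\cdot)$ over the circle $|z|=r$ is a smooth even function of $r$. We write it as
$$k(x,x)+k^{(2)}(x)\,r^2+O(r^4).$$
This defines two smooth functions $k(x,x)$ and $k^{(2)}(x)$. We put
$$\cQ[k]=\sum_{i,j}k(x_i,x_j),$$
with the terms $i=j$ included. We say that $k$ is \emph{neutral} if $\int k(x,y)\,\dd y=0$.

For a smooth family $\rho_t$, choose isothermal coordinates $z_t$ smoothly in $t$. Then $G_t+\log|z_t(x)-z_t(y)|$ is smooth in all variables, so $\dot G$ is a kernel. As $y\to x$ in a unit direction $e$, we have $\pa_t\log d_t(x,y)\to\frac12\dot\rho(e,e)$. Hence $\dot G(x,x)=\dot m(x)-\frac14\mathrm{tr}\,\dot\rho$. In particular,
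\begin{equation}\label{dotH}
\dot G\text{ is neutral and }\dot H=\tfrac12\cQ[\dot G]\quad\text{if the area element is fixed.}
\end{equation}
Applied to the flow of a real vector field $v$, the same formula shows that $k_v:=(v_x+v_y)G$ is a kernel with
\begin{equation}\label{kv}
k_v(x,x)=vm(x)-\tfrac12\dv v(x).
\end{equation}

\subsection{A priori estimates}
The first part of the next lemma follows \cite{GZ}. The second is a crude form of an estimate in \cite{Th}.

\begin{lem}\label{rough}
{\rm(a)} With high probability, every Lipschitz function $f$ satisfies
$$\Big|\cS[f]-N\!\int f\Big|\le N^{1/2}\log N\cdot\mathrm{Lip}(f).$$

{\rm(b)} A given ball of radius $h$ contains at least $n$ particles with probability at most $(CN)^n\ee^{-\beta n(n-1)/2}$. Thus the expected number of particles in it is $O(\log N)$, and with high probability all such balls contain $O(\log^2N)$ particles.
\end{lem}

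\begin{proof}
(a) Let $p_s$ be the heat kernel, $t=1/N$, and $G^t=2\pi\int_t^\infty(p_s-1)\,\dd s$. Then $G\ge G^t-2\pi t$ and $G^t(x,x)\le C\log N$. Therefore
$$H\ge\tfrac12I-CN\log N,\qquad I:=\sum_{i,j}G^t(x_i,x_j).$$
By Jensen's inequality, $\int\ee^{-\beta H-\cS[V]}\ge\ee^{-CN\log N}$. So $I\le C'N\log N$ with high probability. If $\int f=0$, then $|\cS[\ee^{t\Delta/2}f]|^2\le I\int|\nabla f|^2/2\pi$ by the Cauchy--Schwarz inequality. Finally, $|f-\ee^{t\Delta/2}f|\le Ch\,\mathrm{Lip}(f)$.

(b) Fix $x_{n+1},\dots,x_N$ and use a normal coordinate at the center of the ball. The conditional density of the first $n$ particles is $p=\ee^{\Psi}\prod_{i<j\le n}|z_i-z_j|^\beta$, with $\Delta_i\Psi\ge-CN$.

Suppose that these particles lie in the ball, and displace them independently and uniformly in discs of radius $Lh$. The average of $\Psi$ is at least $\Psi-CL^2n$. If $L$ is a large constant, the average of each $\log|z_i-z_j|$ exceeds its initial value by at least $1$. Jensen's inequality gives
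$$p\le\ee^{Cn-\beta n(n-1)/2}(\pi L^2h^2)^{-n}.$$
We integrate over the ball in each variable and sum over the choices of $n$ particles.
\end{proof}

\begin{lem}\label{one}
We have $n_1\le C\log N$ and $n_2=\tO(1)$. Both functions are H\"older continuous, with a fixed exponent and with constant $N^C$. If $d_*=\min_{j\ne1}d(x_1,x_j)$ and $q=2+\beta/2$, then $\|1/d_*\|_{L^q}=\tO(N^{1/2})$.
\end{lem}

\begin{proof}
Let $p$ be the conditional density of $x_1$ given the other particles. Then $\Delta\log p\ge2\pi\beta\delta_{x_j}-CN$ for each $j\neq1$. It follows that
\begin{equation}\label{submean}
p(y)\le CN\min\{1,d(y,x_j)/h\}^{\beta}\int_{B(y,5h)}p .
\end{equation}
Indeed, if $d(y,x_j)>h$, this is the mean value inequality. Otherwise, in a normal coordinate at $x_j$, we bound the subharmonic function $p\,|z|^{-\beta}\ee^{CN|z|^2}$ by its Poisson integrals over the circles of radii between $2h$ and $3h$.

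Applying \eqref{submean} in one or two variables and using Lemma \ref{rough}(b), we get the bounds on $n_1$ and $n_2$. Also,
$$\int_{B(x_j,h)}p(y)\,d(y,x_j)^{-q}\,\dd y\le Ch^{-q}\int_{B(x_j,6h)}p.$$
Summing over $j$ and taking expectations gives the bound on $d_*$.

Now let $r=d(y,y')\le1$. If some $x_j$ lies within $2\sqrt r$ of $y$, then $p(y),p(y')\le N^Cr^{\beta/2}$ by \eqref{submean}. Otherwise $|\nabla p|\le CN^2/\sqrt r$ between $y$ and $y'$. So $p$ is H\"older continuous with constant $N^C$. Since $n_1(y)=\E\,p(y)$ and $n_2(y,y')=\frac{N-1}Nn_1(y')\,\E[p(y)\,|\,x_2=y']$, the same holds for $n_1$ and $n_2$.
\end{proof}

\begin{lem}\label{sums}
Suppose that $|\nabla^jk|\le Cd^{-j}$ for $j=0,1,2$ and that $\int k(x,y)\,\dd y=0$. Then with high probability $\sum_{i\ne j}k(x_i,x_j)=\tO(N^{7/4})$. Moreover,
$$\Big\|\sum_{j\ne1}\nabla_xk(x_1,x_j)\Big\|=\tO(N^{5/6}).$$
\end{lem}

\begin{proof}
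Cut off $k(x_i,\cdot)$ smoothly at distance $r\ge h$ from $x_i$. The outer part has Lipschitz constant $C/r$ and integral $O(r^2)$. The inner part involves $\tO(Nr^2)$ particles. The first claim follows from Lemma \ref{rough} with $r=N^{-1/4}$.

The function $\nabla_xk(x_1,\cdot)$ also has integral zero. Its outer part has Lipschitz constant $C/r^2$ and integral $O(r)$. With high probability its inner part contributes $\tO(Nr+1/d_*)$. We take $r=N^{-1/6}$. The exceptional event is controlled by Lemma \ref{one} and H\"older's inequality.
\end{proof}

\subsection{Abel--Jacobi map}
Let $\Lambda$ be the period lattice of $\vartheta$, and put
$$\cA=\sum_i\int^{x_i}\vartheta\ \in\ \C^g/\Lambda .$$
In genus zero, $\cA$ is constant.

\begin{prop}\label{AJ}
If $|F|\le1$ and $F$ depends only on the particles in $U$, then $\|\E[F\,|\,\cA]-\E F\|\approx0$, uniformly in $F$.
\end{prop}

\begin{proof}
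We may assume that $g\ge1$ and $\E F=0$. Let $\eta_1,\dots,\eta_{2g}$ be real harmonic forms representing a basis of $H^1(M,\Z)$. The functions $\Theta_l=\sum_i\int^{x_i}\eta_l\in\R/\Z$ are the real coordinates of $\cA$. Choose closed forms $\xi_j$ which vanish on $U$ and satisfy $\int\eta_l\wedge\xi_j=\delta_{jl}$.

Let $X_j$ be the vector field whose contraction with the area form is $\xi_j/N$, and let it move all particles simultaneously. Its flow preserves area, $F$, and $\cS[V]$. By Lemma \ref{rough}(a), the matrix $\Gamma=(X_j\Theta_l)$ is close to the identity with high probability. Let $0\le\varphi\le1$ be a smooth function of $\Gamma$, equal to $1$ near the identity and supported in $\|\Gamma-\mathrm{Id}\|\le\frac12$.

For $n\in\Z^{2g}\setminus\{0\}$ put $X=\sum n_jX_j/|n|$ and $\gamma=n\cdot\Gamma n/|n|^2$. Integrating by parts $r$ times along $X$, we get
\begin{equation}\label{phase}
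\big|\E\,F\varphi\,\ee^{2\pi in\cdot\Theta}\big|\le(2\pi|n|)^{-r}\,\E|\mathcal D^r\varphi|,\qquad \mathcal D\varphi:=X\Big(\frac\varphi\gamma\Big)-\beta(XH)\frac\varphi\gamma .
\end{equation}
For $j\ge1$, both $X^j\varphi$ and $X^j\gamma$ are $O(N^{-j})$. Since $X$ preserves area, $N^j(X_x+X_y)^jG$ satisfies the hypotheses of Lemma \ref{sums}. Hence for every $s<\infty$,
\begin{equation}\label{XH}
\|X^jH\|_{L^s}\le C_{j,s}N^{-j/10}
\end{equation}
when $j\ge2$. For integers $s\ge1$, integration by parts gives
$$\beta\,\E(XH)^{2s}=(2s-1)\,\E\,(XH)^{2s-2}X^2H.$$
So $\|XH\|_{L^{2s}}^2\le C\|X^2H\|_{L^s}$, and \eqref{XH} also holds for $j=1$.

Each term of $\mathcal D^r\varphi$ contains $r$ derivatives in total. Therefore \eqref{phase} is $O(|n|^{-r}N^{-r/10})$. Also $\E F\varphi\approx0$. Summing the Fourier series, we see that the image of $F\varphi\,\P$ under $\cA$ has total variation $\approx0$. Since $\E(1-\varphi)\approx0$, the bounded function $\E[F\,|\,\cA]$ is $\approx0$ in $L^1$, and hence in $L^2$.
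\end{proof}

\section{Debye screening}\label{s:debye}

We now prove a stronger form of Theorem \ref{C}, in which only the anti-holomorphic derivatives have to be localized.

By an \emph{observable} we mean a bounded symmetric complex function on $M^N$ whose weak gradient off the diagonals lies in $L^q(\P)$ for some $q>2$. By Lemma \ref{one}, $\cQ[k]$ is an observable for every kernel $k$. Put
$$|\bar DF|^2=4\sum_i\rho(z_i)^{-1}|\bp_iF|^2,\qquad \lambda(x)=2\pi\beta N+2\beta_*K(x)+\Delta V(x).$$
For real $F$ we have $|\bar DF|=|\nabla F|$.

\begin{prop}\label{key}
Let $0<\beta\le2$, $0\le a<1$, and suppose that $\lambda:=\min\lambda(x)>0$. Let $F,F'$ be observables such that, for all $i$, $\bp_iF=0$ when $x_i\notin S$ and $\bp_iF'=0$ when $x_i\notin S'$. Then
$$|\E\,F\overline{F'}|\le\frac{\ee^{-a\sqrt\lambda\,d(S,S')}}{(1-a^2)\lambda}\|\bar DF\|\,\|\bar DF'\|+\big\|\E[F\,|\,\cA]\big\|\,\|F'\| .$$
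\end{prop}

The proof occupies the next three subsections. Throughout the proof, $N$ is fixed and constants may depend on it.

\subsection{Curvature of the Gibbs measure}
Off the diagonals, write $\P=\ee^{-\psi}\prod\dd^2z_i$ in local coordinates. The Levi form of $\psi$ does not depend on the coordinates, and we call it the \emph{curvature} of the measure. We have
$$m(z)=(G+\log|z-w|)\big|_{w=z}+\tfrac12\log\rho,\qquad \pa\bp\log\rho=-\tfrac12K\rho .$$
By \eqref{ddG}, $\pa\bp m=\pi\rho-\pi|\vartheta|^2-K\rho/4$, and so
\begin{equation}\label{curv}
\sum_{i,j}\pa_i\bp_j\psi\;v_i\bar v_j=\frac14\sum_i\lambda(x_i)\rho(z_i)|v_i|^2-\frac{\pi\beta}2\Big|\sum_i\vartheta(z_i)v_i\Big|^2 .
\end{equation}
The first term is a product K\"ahler metric, which we denote by $\omega_0$. Let $M^N_*$ be the complement of the diagonals.

\subsubsec{The genus zero case}
We put $Y=M^N_*$ and $\mu=\P$. The curvature of $\mu$ is $\omega_0$.

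\subsubsec{The positive genus case}
We pass to the covering space
$$Y=\{(x,\zeta)\in M_*^N\times\C^g:\ \zeta\equiv\cA(x)\bmod\Lambda\}.$$
For $w\in\C^g$, let $\mu=\mu_w$ be the lift of $\P$ multiplied by $C\ee^{-\pi\beta|\zeta-w|^2/2}$. The Gaussian factor cancels the last term of \eqref{curv}, so the curvature of $\mu_w$ is again $\omega_0$. We choose $C$ so that the projections of $\mu_w$ to $M^N$, averaged over $w\in\C^g/\Lambda$, give $\P$.

\begin{lem}\label{hol}
If $\beta\le2$, then a symmetric holomorphic function in $L^2(Y,\mu)$ depends only on $\zeta$. In genus zero it is constant.
\end{lem}

\begin{proof}
Near a point at which only two particles coincide, the function has a Laurent series in even powers of $z=z_i-z_j$. The density of $\mu$ is comparable to $|z|^\beta$, and $|z|^{\beta-4}$ is not integrable when $\beta\le2$. So there are no negative powers.

The remaining points of the diagonals form a set of codimension two and are removable. Thus the function is holomorphic on the corresponding cover of the symmetric product of $M$. By Abel's theorem, the fibers of $\zeta$ there are projective spaces, so the function is constant on them.
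\end{proof}

\subsection{Weights and complete metrics}
We want to multiply the $i$-th component of a $(0,1)$-form by $\ee^{f(x_i)}$, where
$$f(x)=a\sqrt\lambda\,d(x,S).$$
Since $Y$ is not complete, we have to modify both these weights and the metric near the diagonals.

\begin{lem}
For $\kappa>0$ there is a $1$-Lipschitz map $\Pi:\R^N\to\R^N$ such that $|\Pi_i(t)-t_i|\le N\kappa$, and $\Pi_i(t)=\Pi_j(t)$ whenever $|t_i-t_j|\le2\kappa$.
\end{lem}

\begin{proof}
Let $\Pi(t)$ be the minimizer of $\frac12|s-t|^2+\kappa\sum_{i<j}|s_i-s_j|$ over $s\in\R^N$. This is the proximal map of a convex function, so it is $1$-Lipschitz. It satisfies
$$t_i-\Pi_i=\kappa\sum_{l\ne i}e_{il},$$
where $e_{il}\in[-1,1]$ and $e_{il}=\mathrm{sign}(\Pi_i-\Pi_l)$ if $\Pi_i\ne\Pi_l$. Suppose that $\Pi_i>\Pi_j$. Then $e_{ij}=1=-e_{ji}$, and $e_{il}\ge e_{jl}$ for all other $l$. Hence $t_i-t_j>2\kappa$.
\end{proof}

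Put $f_i=\Pi_i(f(x_1),\dots,f(x_N))$. Each $f_i$ is Lipschitz on $M^N$ with constant $a\sqrt\lambda$. Equivalently, $|\bp f_i|_{\omega_0}\le a$.

Choose $t_0>1$ so large that $G(x,y)\ge t_0-1$ implies $|f(x)-f(y)|\le2\kappa$. Let $\phi\le0$ be smooth, with $\phi(t)=0$ for $t\le t_0$ and $\phi(t)=-\log t$ for $t\ge2t_0$. Multiply $\P$ and $\mu$ by
$$\exp\Big(-\ve\sum_{i<j}\phi(G_{ij})\Big),\qquad G_{ij}=G(x_i,x_j),$$
and call the resulting measures $\P_\ve$ and $\mu_\ve$. As $\ve\to0$, this factor tends to $1$ in every $L^s(\P)$, $s<\infty$. It is at least $1$, so Lemma \ref{hol} applies to $\mu_\ve$.

Let $\omega_\ve$ be the curvature of $\mu_\ve$. By \eqref{ddG}, the Levi form of $G$ is bounded off the diagonal. Therefore
$$\omega_\ve\ge(1-C\ve)\,\omega_0+\ve\sum_{i<j}1_{\{G_{ij}\ge2t_0\}}\,|\pa\log G_{ij}|^2 .$$
For small $\ve$ it follows that $\omega_\ve$ is a complete K\"ahler metric on $Y$.

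Given a point of $Y$, join $i$ and $j$ if $G_{ij}\ge t_0$ at that point, and call the components of this graph \emph{clusters}. The construction has the following property:
\begin{equation}\label{product}
\parbox{.82\textwidth}{near the given point, $\omega_\ve$ is a product of K\"ahler metrics, one for each cluster, and $f_i=f_j$ whenever $i$ and $j$ belong to the same cluster.}
\end{equation}

\subsection{The weighted estimate}
In this subsection, norms are taken with respect to $\omega_\ve$ and $\mu_\ve$. The curvature of the measure equals the metric. So the Bochner--Kodaira identity for compactly supported $(0,1)$-forms reads
\begin{equation}\label{BK}
\|\bp\alpha\|^2+\|\bp^*\alpha\|^2=\|\nabla^{0,1}\alpha\|^2+\|\alpha\|^2 .
\end{equation}
By completeness, such forms are dense in $\mathrm{Dom}\,\bp\cap\mathrm{Dom}\,\bp^*$ in the graph norm, see \cite[Chapter VIII]{De}. Hence $\Box=\bp\bp^*+\bp^*\bp\ge1$ on $(0,1)$-forms, and \eqref{BK} is its quadratic form.

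Let $\alpha=\Box^{-1}\bp F$. The form $\bp^*\bp\alpha=\bp(F-\bp^*\alpha)$ is both closed and orthogonal to all closed forms, so it vanishes. Thus $F-\bp^*\alpha=BF$, where $B$ is the orthogonal projection onto holomorphic functions. We obtain
\begin{equation}\label{rep}
\langle F,F'\rangle=\langle\alpha,\bp F'\rangle+\langle BF,F'\rangle .
\end{equation}

The function $BF$ is symmetric. By Lemma \ref{hol} it depends only on $\zeta$, and so does the Gaussian factor. It follows that $\|BF\|^2=\langle\E_\ve[F\,|\,\cA],BF\rangle$, whence $\|BF\|\le\|\E_\ve[F\,|\,\cA]\|$.

Let $\Omega$ multiply the $\dd\bar z_i$-component of a form by $\ee^{f_i}$. By \eqref{product}, the bundle of $(0,1)$-forms splits locally into orthogonal parallel subbundles, one for each cluster, and $\Omega$ is a real scalar on each of them. In particular, $\Omega$ is self-adjoint and preserves the domain of \eqref{BK}. For a section $\alpha'$ of one of these subbundles,
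$$\mathrm{Re}\,\big(\nabla^{0,1}\alpha',\nabla^{0,1}(\ee^{2f_i}\alpha')\big)=|\nabla^{0,1}(\ee^{f_i}\alpha')|^2-|\bp f_i|^2\,|\ee^{f_i}\alpha'|^2$$
pointwise. With $a_\ve^2=a^2/(1-C\ve)$, we conclude that
$$(1-a_\ve^2)\|\Omega\alpha\|^2\le\mathrm{Re}\,\langle\Box\alpha,\Omega^2\alpha\rangle\le\|\Omega\,\bp F\|\,\|\Omega\alpha\| .$$
Therefore
$$|\langle\alpha,\bp F'\rangle|\le(1-a_\ve^2)^{-1}\|\Omega\,\bp F\|\,\|\Omega^{-1}\bp F'\| .$$

Squared norms of forms in $\omega_\ve$ are at most $(1-C\ve)^{-1}$ times those in $\omega_0$, and $|\bp F|^2_{\omega_0}\le|\bar DF|^2/\lambda$. Moreover, $f_i\le N\kappa$ when $x_i\in S$, and $f_i\ge a\sqrt\lambda\,d(S,S')-N\kappa$ when $x_i\in S'$.

We insert these bounds in \eqref{rep}. In positive genus we then average over $w$ and apply the Cauchy--Schwarz inequality, which replaces $\mu_\ve$ by $\P_\ve$. Now let $\ve\to0$. The gradient terms converge by H\"older's inequality, since $q>2$. The conditional expectations converge because $F$ is bounded and $\P_\ve\to\P$ in total variation. Finally let $\kappa\to0$. This proves Proposition \ref{key}. \qed

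\subsection{Local observables}
\begin{proof}[Proof of Theorem \ref{C}]
Apply Proposition \ref{key} to $F-\E F$ and $F'$ with $V=0$, and use Proposition \ref{AJ}.
\end{proof}

From now on $0<\beta\le2$. We call an observable \emph{moderate} if $\sup|F|+\|\nabla F\|\le N^C$ for some fixed $C$.

\begin{cor}\label{cluster}
Let $F,F'$ be moderate, and let $F$ depend only on the particles in a closed set $S\subset U$. Suppose that $F'$ is holomorphic in every particle within distance $\ell$ of $S$, or that it is anti-holomorphic in every such particle. Then $\E FF'\approx\E F\,\E F'$.
\end{cor}

\begin{proof}
In the first case, apply Propositions \ref{key} and \ref{AJ} to $\bar F-\E\bar F$ and $F'$, with $a=\frac12$. Here $\sqrt\lambda\,\ell$ is at least a multiple of $\log^2N$. The second case follows by conjugation.
\end{proof}

Take $F$ and $F'$ to be the linear statistics of bump functions of radius $N^{-A}$, with $A$ arbitrarily large. By the H\"older continuity in Lemma \ref{one}, we get
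\begin{equation}\label{short}
n_2^T(x,y)\approx0\qquad\text{if }d(x,y)\ge2\ell .
\end{equation}

\section{Ward's equations and sum rules}

In this section $V=0$. We use Ward's equations first to show that the gas is locally isotropic, and then to prove a sum rule for its two-point function. For Ward's equations of Coulomb gases see \cite{ZW,AHM}. The principle that clustering implies sum rules is reviewed in \cite{Ma}.

Let a real vector field $v$ act on all particles. Integration by parts and \eqref{kv} give \emph{Ward's equation}
\begin{equation}\label{ward}
\E\,vF=\E\,FW_v,\qquad W_v=\beta\,vH-\cS[\dv v]=\frac\beta2\cQ[k_v]-\beta_*\cS[\dv v].
\end{equation}
In particular $\E W_v=0$, so $\E\,vF=\Cov(F,W_v)$.

\subsection{Local isotropy}
\begin{prop}\label{iso}
In a normal coordinate at any point $p$, for $|y|,|y'|\le9\ell$ and $t\in\R$,
$$n_1(\ee^{it}y)=n_1(y)+\tO(N^{-3/2}),\qquad n_2(\ee^{it}y,\ee^{it}y')=n_2(y,y')+\tO(N^{-3/2}).$$
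Moreover, $n_1=1+\tO(N^{-1})$ uniformly on $M$.
\end{prop}

\begin{proof}
Let $D$ be a coordinate disc about $p$ of small fixed radius. Let $v$ be a smooth vector field on $M$ which generates the rotations $z\mapsto\ee^{it}z$ on $2D$. Let $u$ be a smooth function on $M$ with $\Delta u=2\pi$ on $2D$. After subtracting a harmonic polynomial, we may assume that $u$ is radial up to $O(|z|^5)$. Put
$$k(x,y)=k_v(x,y)-vu(x)-vu(y).$$
Rotations preserve harmonic functions and $\log|z-w|$. So $k$ is smooth on $\bar D\times M$ and harmonic in $x\in D$. We have
$$W_v=\frac\beta2\cQ[k]+\cS[r],\qquad r=\beta N\,vu-\beta_*\dv v=O(N|z|^5+|z|^3).$$

Let $F\ge0$ be a smooth moderate observable of the particles in $|z|\le10\ell$. Let $\theta$ be a smooth cutoff equal to $1$ on $|z|\le12\ell$ and supported in $|z|\le13\ell$. We claim that $\Cov(F,\cQ[k])\approx0$.

A smooth function on $M$ which is harmonic on $D$ is the sum of two smooth functions, one holomorphic and one anti-holomorphic on $\frac12D$: we cut off its holomorphic part. We apply this splitting to $k(x,\cdot)$. It shows that
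$$\sum_{i,j}(1-\theta(x_i))\,k(x_i,x_j)$$
is the sum of two moderate observables, one holomorphic and one anti-holomorphic in the particles in $|z|<12\ell$. By Corollary \ref{cluster}, its covariance with $F$ is $\approx0$.

In the remaining sum $\sum_{i,j}\theta(x_i)k(x_i,x_j)$, we expand $k$ in powers of $z(x_i)$ and $\bar z(x_i)$. The terms of degree greater than $n$ contribute $O(N^2\ell^{\,n})$ in the supremum norm. Each term has the form $F_1F_2$, where $F_1$ is $\cS[\theta z^n]$ or its conjugate, and $F_2$ is the linear statistic of a smooth function harmonic on $D$. Two applications of Corollary \ref{cluster} give
$$\E\,FF_1F_2\approx\E\,FF_1\;\E F_2\approx\E F\;\E F_1\;\E F_2 .$$
Similarly $\E F_1F_2\approx\E F_1\,\E F_2$. Since $n$ is arbitrary, the claim follows.

Corollary \ref{cluster} also gives $\Cov(F,\cS[(1-\theta)r])\approx0$. By Lemma \ref{rough}(b), $\cS[\theta r]=\tO(N^{-3/2})$ with high probability. Thus \eqref{ward} yields
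$$\E\,vF\approx\tO(N^{-3/2})\,\E F .$$
Take for $F$ the sum over $i\ne j$ of a bump function at $y$, evaluated at $x_i$, times a bump function at $y'$, evaluated at $x_j$. Let both bumps have radius $N^{-A}$. We apply the last estimate to all rotations of $F$ and integrate in the angle. By Lemma \ref{one}, and since $\rho$ is radial up to $O(\ell^3)$, this proves the statement on $n_2$. The proof for $n_1$ is the same.

If $d(y,y')\le\ell$, then by continuity there is a point $p$ between $y$ and $y'$ whose normal coordinate satisfies $|z(y)|=|z(y')|$. Hence $n_1(y)-n_1(y')=\tO(N^{-3/2})$. Any two points are joined by $O(N^{1/2})$ such steps, and $\int n_1=1$.
\end{proof}

Define the second moment
$$\mathfrak m(x)=N^2\int d(x,y)^2\,n_2^T(x,y)\,\dd y .$$
By \eqref{short} and Lemma \ref{one}, $\mathfrak m=\tO(1)$.

\begin{cor}\label{trace}
For every kernel $k$,
\begin{equation}\label{tr1}
N^2\iint\big(k(x,y)-k(x,x)\big)\,n_2^T(x,y)=\int k^{(2)}\mathfrak m+\tO(N^{-1/2}).
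\end{equation}
If $k$ is neutral and $e:=N(n_1-1)$, then
\begin{equation}\label{tr2}
\E\,\cQ[k]=\iint k(x,y)e(x)e(y)+\int k^{(2)}\mathfrak m+\tO(N^{-1/2})=\tO(1).
\end{equation}
\end{cor}

\begin{proof}
Fix $x$ and use a normal coordinate at $x$. By \eqref{short} we may restrict $y$ to $|z|\le3\ell$. There $n_2^T(x,y)\rho(y)$ is within $\tO(N^{-3/2})$ of a radial function. So we may replace $k(x,\cdot)$ by its circular means, with an error $\tO(N^2\ell^2N^{-3/2})=\tO(N^{-1/2})$. The terms of order $|z|^4$ contribute $\tO(N^{-1})$. This proves \eqref{tr1}.

Equation \eqref{tr2} follows from \eqref{tr1}, \eqref{neutral}, and the bound $e=\tO(1)$.
\end{proof}

\subsection{Sum rules}
The second statement below is the Stillinger--Lovett sum rule.

\begin{prop}\label{rules}
We have $\|e\|_{H^{-1}}=O(N^{-\delta})$. For every smooth function $\varphi$,
$$\int\varphi\,\mathfrak m=-\frac2{\pi\beta}\int\varphi+\tO(N^{-1/6}).$$
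\end{prop}

\begin{proof}
Let $f$ be smooth and real with $\int f=0$, and let $v=\nabla f$. Then $\int k_v(x,y)\,\dd y=2\pi f(x)$. So $k=k_v-2\pi f(x)-2\pi f(y)$ is neutral, and
\begin{equation}\label{Wgrad}
W_v=2\pi\beta N\,\cS[f]+\frac\beta2\cQ[k]-\beta_*\cS[\Delta f].
\end{equation}
Taking expectations and using \eqref{tr2}, we get $\int fe=\tO(N^{-1})$. This estimate is linear in $f$ and involves a fixed number of its derivatives. Thus $\|e\|_{H^{-s}}=\tO(N^{-1})$ for some $s$. Interpolation with $\|e\|_{L^2}=\tO(1)$ proves the first statement.

Now let $f'$ be smooth, real, and supported in $U$. By Lemma \ref{sums}, $\|\nabla\cQ[k]\|=\tO(N^{4/3})$. Propositions \ref{key} and \ref{AJ}, with $a=0$, give
$$\Cov(\cS[f'],\cQ[k])=\tO(N^{5/6}),\qquad \Cov(\cS[f'],\cS[\Delta f])=O(1).$$
So \eqref{ward} with $F=\cS[f']$, together with \eqref{Wgrad}, shows that
$$\Cov(\cS[f],\cS[f'])=\frac1{2\pi\beta}\int\nabla f\cdot\nabla f'+\tO(N^{-1/6}).$$
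On the other hand, by \eqref{neutral} and \eqref{tr1} this covariance equals
$$-\frac{N^2}2\iint\big(f(x)-f(y)\big)\big(f'(x)-f'(y)\big)n_2^T=-\frac14\int(\nabla f\cdot\nabla f')\,\mathfrak m+\tO(N^{-1/2}).$$
This proves the sum rule for $\varphi=\nabla f\cdot\nabla f'$.

Every smooth function is a finite sum of such products. To see this, use a partition of unity and the identity
$$\varphi\,|\nabla t|^2=\nabla t\cdot\nabla(\varphi t)-\nabla(t^2/2)\cdot\nabla\varphi,$$
where $t$ is a function without critical points on the support of $\varphi$.
\end{proof}

\subsection{Variation of the metric}
\begin{proof}[Proof of Theorem \ref{D}]
Both $Z_N$ and $\Det$ are invariant under diffeomorphisms. By Moser's argument \cite{Mo}, we may therefore assume that the area element does not depend on $t$. Then \eqref{dotH} gives
$$\frac{\dd}{\dd t}\log Z_N=-\frac\beta2\,\E\,\cQ[\dot G].$$
As an operator on functions of mean zero, $\dot G=G\dot\Delta G/2\pi$. Hence
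$$\Big|\iint\dot G(x,y)e(x)e(y)\Big|\le C\|e\|_{H^{-1}}^2.$$
By \eqref{tr2} and Proposition \ref{rules},
$$\frac{\dd}{\dd t}\log Z_N=\frac1\pi\int\dot G^{(2)}+O(N^{-\delta}).$$
The theorem now follows from Lemma \ref{det}.
\end{proof}

\section{Partition functions}

Theorem \ref{D} determines how the free energy depends on the metric. To find its dependence on $N$, we show that insertions of particles at two distant places do not interact.

For a metric $\gamma$ of integer area $N$, put $\cZ(\gamma)=Z_N(\gamma/N)$ and
$$\mathcal W(\gamma)=\log\cZ(\gamma)-\frac12\log\frac{\Det(\gamma)}N .$$
The spectral zeta function equals $\chi/6-1$ at the origin. Therefore
\begin{equation}\label{W}
\mathcal W(N\rho)=\log Z_N(\rho)-\frac12\log\Det(\rho)+\frac\chi{12}\log N .
\end{equation}
Fix a metric $\rho_0$ of area one and put $w_N=\mathcal W(N\rho_0)$. We integrate Theorem \ref{D} along the segment from $\rho_0$ to $\rho$, normalized to area one. This gives
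\begin{equation}\label{fixedN}
\mathcal W(N\rho)=w_N+O(N^{-\delta}),
\end{equation}
uniformly on compact sets of metrics.

We identify a conformal metric with its area measure. If $\gamma$ is conformal to $\rho$, then Green's function of $\gamma/N$ is
$$G(x,y)-\frac{G\gamma(x)+G\gamma(y)}N+\frac{\langle\gamma,G\gamma\rangle}{N^2}.$$
Substituting this in the definition of $\cZ(\gamma)$, we get
\begin{equation}\label{weyl}
\cZ(\gamma)=\frac{\ee^{-\beta\langle\gamma,G\gamma\rangle/2}}{N!}\int\exp\Big(-\beta H+\cS\Big[\beta\,G\gamma+\beta_*\log\frac\gamma\rho\Big]\Big)\,\dd x_1\cdots\dd x_N ,
\end{equation}
where $G$, $H$ and $\dd x$ refer to $\rho$. We also use Polyakov's formula \cite{OPS}:
\begin{equation}\label{polyakov}
\log\frac{\Det(\ee^{\varphi}\rho)}{\mathrm{Area}(\ee^{\varphi}\rho)}=\log\Det(\rho)-\frac1{48\pi}\int\big(|\nabla\varphi|^2+4K\varphi\big).
\end{equation}

\subsection{Insertion of particles}
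We work in the conformal class of $\rho_0$. Fix coordinate discs $D,D'\subset U$ with disjoint closures and with centers $p,p'$. Let $\nu,\nu'$ be smooth radial probability measures with compact supports in $D,D'$, respectively.

\begin{prop}\label{commute}
Let $\gamma=N\rho$, where $\rho$ ranges over a compact set of conformal metrics of area one. Then
$$\mathcal W(\gamma+\nu+\nu')-\mathcal W(\gamma+\nu)-\mathcal W(\gamma+\nu')+\mathcal W(\gamma)\approx0 .$$
\end{prop}

\begin{proof}
Since $\nu$ and $\nu'$ have disjoint supports, the determinants cancel exactly by \eqref{polyakov}. It remains to treat $\cZ$.

Since $\nu$ is radial, the potential $G(\delta_p-\nu)$ equals, up to a constant, a function $u$ with compact support in $D$. Put
$$V=\beta u-\beta_*\log(1+\nu/\gamma),$$
and define $V'$ in the same way. We denote the correlation functions of the gases with metrics $\gamma+\nu$, $\gamma+\nu'$ and $\gamma+\nu+\nu'$ by $n^{\nu}$, $n^{\nu'}$ and $\hat n$. The symbol $\E$ refers to $\gamma$.

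Placing one particle at $p$ in \eqref{weyl}, we find
\begin{equation}\label{ins1}
\cZ(\gamma+\nu)\,n_1^{\nu}(p)=C_p\,\cZ(\gamma)\,\E\,\ee^{-\cS[V]}
\end{equation}
with a non-random factor $C_p$. The same holds at $p'$. Since $\int u\,\dd(\delta_{p'}-\nu')=0$, placing particles at both points gives
\begin{equation}\label{ins2}
\cZ(\gamma+\nu+\nu')\,\hat n_2(p,p')=C_pC_{p'}\,\cZ(\gamma)\,\E\,\ee^{-\cS[V+V']}.
\end{equation}
We show that the expectation and the two-point function in \eqref{ins2} factorize, with relative error $\approx0$.

\subsubsec{The expectations}
Let $\nu_1$ be a smooth radial probability measure at $p$, of radius $Lh$ and with density $O(N/L^2)$. Let $u_1\ge0$ be the compactly supported potential of $\delta_p-\nu_1$. Write $V=V_0+\beta u_1$, and likewise for $V'$. If $L$ is a large constant, then $sV_0+tV_0'$ is admissible for $0\le s,t\le1$.

Put $F=\ee^{-\beta\cS[u_1]}$ and $F'=\ee^{-\beta\cS[u_1']}$. Under all these measures $n_1\le C\log N$. The gradient of $\ee^{-\beta u_1}$ has a singularity of order $|z|^{\beta-1}$, so $F$ and $F'$ are moderate. Since $\int u_1=O(1/N)$, Jensen's inequality shows that their means are at least $N^{-C}$.

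The derivative $\pa_s\pa_t\log\E\,\ee^{-\cS[sV_0+tV_0']}$ is a covariance of $\cS[V_0]$ and $\cS[V_0']$. The derivative $\pa_t\,\E^{V_0+tV_0'}F$ is a covariance of $F$ and $-\cS[V_0']$. By Corollary \ref{cluster} both are $\approx0$, and
$$\frac{\E\,\ee^{-\cS[V_0+V_0']}}{\E\,\ee^{-\cS[V_0]}\;\E\,\ee^{-\cS[V_0']}}\approx1,\qquad \E^{V_0+V_0'}FF'\approx\E^{V_0}F\;\E^{V_0'}F' .$$
Together these give
$$\frac{\E\,\ee^{-\cS[V+V']}}{\E\,\ee^{-\cS[V]}\;\E\,\ee^{-\cS[V']}}\approx1 .$$

\subsubsec{The correlation functions}
The function $\hat n_2(\cdot,p')/\hat n_1(p')$, restricted to $D$, is the one-point function of the gas with metric $\gamma+\nu$ reweighted by $\ee^{-\cS[V']}$. We carry out this reweighting in two steps, first by $\ee^{-\cS[V_0']}$ and then by $F'$. As above, each step changes the mean of a moderate observable in $D$ by $\approx0$.

All one-point functions are close to $1$ by Proposition \ref{iso}. Using small bump functions as in \eqref{short}, we get
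$$\frac{\hat n_2(p,p')}{\hat n_1(p')}\approx n_1^{\nu}(p),\qquad\text{and similarly}\qquad \frac{\hat n_2(p,p')}{\hat n_1(p)}\approx n_1^{\nu'}(p').$$
By \eqref{short}, $\hat n_2(p,p')\approx\hat n_1(p)\hat n_1(p')$. Hence $\hat n_2(p,p')\approx n_1^{\nu}(p)\,n_1^{\nu'}(p')$. The proposition follows by comparing \eqref{ins1} with \eqref{ins2}.
\end{proof}

\begin{cor}\label{linear}
There are constants $\mathfrak f$ and $\mathfrak c$, depending only on $\beta$ and $g$, such that $w_N=\mathfrak fN+\mathfrak c+O(N^{-\delta})$.
\end{cor}

\begin{proof}
Let $N\le n\le n+2r\le4N$. We sum Proposition \ref{commute} over the metrics $\gamma=n\rho_0+i\nu+j\nu'$ with $0\le i,j<r$. After normalization, these metrics lie in a fixed compact set. By \eqref{fixedN},
$$|w_{n+2r}-2w_{n+r}+w_n|\le CN^{-\delta}.$$

Subtract from $w$ its affine interpolation between $N$ and $4N$, and consider a point where the difference is largest in modulus. Apply the last inequality with this point as the midpoint and the nearer of $N,4N$ as an endpoint. It shows that the difference is at most $CN^{-\delta}$ on all of $[N,4N]$.

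The affine functions for $N=2^k$ and $N=2^{k+1}$ thus differ by $O(2^{-k\delta})$ on $[2^{k+1},2^{k+2}]$. Their slopes differ by $O(2^{-k(1+\delta)})$ and their intercepts by $O(2^{-k\delta})$. Summing over $k$ gives the expansion. By \eqref{fixedN}, the constants do not depend on $\rho_0$.
\end{proof}

\subsection{Bulk free energy}
\begin{proof}[Proof of Theorem \ref{A}]
In view of \eqref{W}, \eqref{fixedN} and Corollary \ref{linear}, it remains to show that $\mathfrak f$ does not depend on the genus. Let $M,M'$ be two surfaces of area one, and put $s=N^{-1/4}$.

Cut $M$ into finitely many pieces with piecewise smooth boundaries, each lying in an area-preserving chart. Subdivide them into cells of size $\sqrt s$. On each cell the metric is constant, with determinant one, up to a factor $1+O(\sqrt s)$. Pack the cells with squares of side $s$ for these constant metrics. The remaining set has area $O(\sqrt s)$.

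Do the same on $M'$, and discard squares until the two numbers of squares agree. Matching the squares gives area-preserving maps which distort distances by factors $1+O(\sqrt s)$.

Now move the particles independently from $M$ to $M'$. A particle $x$ in a square goes to the corresponding point $x'$. Any other particle goes to a uniform point of the remaining set. This Markov transition sends area to area, so it does not increase the entropy relative to area. The Gibbs variational principle gives
$$\log Z_N'\ge\log Z_N-\beta\,\E\big[H'(x')-H(x)\big].$$

Let $k(x,y)$ and $k_0(x)$ be the averages of $G'(x',y')-G(x,y)$ and of $m'(x')-m(x)$ over the transition. Then $k$ has zero marginals and $\iint|k|\le C$. By \eqref{neutral} and the bound $e=\tO(1)$,
$$\E\big[H'(x')-H(x)\big]=\frac{N^2}2\iint\big(k(x,y)-k_0(x)\big)\,n_2^T(x,y)+\tO(1).$$
By \eqref{short}, only $y\in B(x,2\ell)$ matters. If this ball lies in a square, then $k(x,y)-k_0(x)=O(\sqrt s)$. The other points $x$ have total area $O(\sqrt s+\ell/s)$. For them $\int_{B(x,2\ell)}|k(x,y)|\,\dd y=\tO(\ell^2)$, because the image of the area measure of the ball has density at most one.

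The right-hand side is therefore $\tO(N^{7/8})$. This gives $\mathfrak f'\ge\mathfrak f$, and equality follows by symmetry.
\end{proof}

\subsection{External potentials}
\begin{proof}[Proof of Theorem \ref{B}]
We have $Q=-\beta G\sigma$. Put
$$\sigma_1=\sigma+\frac{\beta_*}{2\pi\beta N}\Delta\log\sigma,\qquad \sigma_2=\sigma+\frac{\beta_*}{2\pi\beta N}\Delta\log\sigma_1 .$$
For large $N$ these are smooth positive probability densities, and for some constant $t$,
$$-NQ=\beta N\,G\sigma_2+\beta_*\log\sigma_2-t+O(N^{-2}).$$
We find $t$ by integrating against $\sigma_2$. Applying \eqref{weyl} with $\gamma=N\sigma_2\rho$, we get
\begin{align*}
\log\E\,\ee^{-N\cS[Q]}={}&\log\frac{Z_N(\sigma_2\rho)}{Z_N(\rho)}+\frac{\beta N^2}2\Big(\langle\sigma,G\sigma\rangle-\langle\sigma_2-\sigma,G(\sigma_2-\sigma)\rangle\Big)\\
&-\beta_*N\int\sigma_2\log\sigma_2+O(N^{-1}).
\end{align*}
By Theorem \ref{A} and \eqref{polyakov}, the first term is
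$$-\frac1{96\pi}\int\big(|\nabla\log\sigma|^2+4K\log\sigma\big)+O(N^{-\delta}).$$
The other terms add up to
$$\frac{N^2}{4\pi\beta}\int|\nabla Q|^2-\beta_*N\int\sigma\log\sigma+\frac{\beta_*^2}{4\pi\beta}\int|\nabla\log\sigma|^2+O(N^{-1}).$$
Since $1-24\beta_*^2/\beta=1-12b^2=c$, the theorem follows.
\end{proof}

\appendix
\section{Variation of the determinant}

We express the classical variational formula for the determinant in terms of the kernel $\dot G$.

\begin{lem}\label{det}
If the area element of $\rho_t$ is fixed, then
$$\frac{\dd}{\dd t}\log\Det(\rho_t)=\frac2\pi\int\dot G^{(2)} .$$
\end{lem}

\begin{proof}
Let $L=-\Delta$, acting on the fixed space of functions of mean zero. Since $\dot G=-2\pi L^{-1}\dot LL^{-1}$, we have
$$I(s):=\Tr\big(\dot LL^{-1}\ee^{-sL}\big)=\frac1{2\pi}\iint\dot G(x,y)\,\pa_sp_s(x,y).$$
The heat kernel has the expansion
$$p_s\sim\frac1{4\pi s}\,\ee^{-d^2/4s}(u_0+su_1+\cdots),$$
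which may be differentiated in $s$. In a normal coordinate at $x$, the function $d^2$ is radial up to $O(|z|^5)$, the functions $u_0$ and $\rho$ are radial up to $O(|z|^3)$, and $u_1$ is radial up to $O(|z|)$.

Thus the measure $\pa_sp_s(x,y)\,\dd y$ is within $O(\sqrt s)$ of a radial measure in total variation. It has mass zero, second moment $4+O(s)$, and fourth absolute moment $O(s)$. Replacing $\dot G$ by its circular means gives
$$I(s)=I_0+O(\sqrt s),\qquad I_0=\frac2\pi\int\dot G^{(2)}.$$

The spectral zeta function satisfies
$$\dot\zeta(w)=-\frac w{\Gamma(w)}\int_0^\infty s^{w-1}I(s)\,\dd s.$$
Its analytic continuation equals $-wI_0+O(w^2)$ near $w=0$. Since $\log\Det=-\zeta'(0)$, the lemma follows.
\end{proof}

\end{document}
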